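\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dd}{\mathcal{D}}
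\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cox}{\mathsf{c}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\WF}{WF}

\begin{document}

\title[Regularity of relative characters]{Regularity of Relative Characters for Nice Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G/H$ be a reductive symmetric space over a local field of characteristic zero, and assume that it is nice in the sense of Sekiguchi. We prove that every relative character $\Theta$ of $G/H$ is a locally integrable function and that $|D|^{1/4}\Theta$ is locally bounded, where $D$ is the discriminant. This extends both parts of Harish-Chandra's regularity theorem.

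The exponents that control the singularities of $\Theta$, over $p$-adic fields as well as over $\R$, are estimated inside the spherical rational Cherednik algebra of radial parts.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper $F$ is a local field of characteristic zero. By restriction of scalars, we may assume that $F$ is either $\R$ or $p$-adic. Let $G$ be the group of $F$-points of a connected reductive group with an involution $\sigma$, and let $H$ be an open subgroup of finite index in $G^\sigma$. The involution splits the Lie algebra as $\g=\h\oplus\q$.

Harish-Chandra's regularity theorem \cite{HC1,HC2} has two parts. An irreducible character of $G$ is a locally integrable function, and this function becomes locally bounded when it is multiplied by the square root of the Weyl discriminant. On $G/H$ the place of characters is taken by \emph{relative characters}. These are the distributions $\Theta(f)=\langle \pi(f)\eta,\xi\rangle$, where $\pi$ is a smooth admissible representation of finite length (a Casselman--Wallach representation if $F=\R$) and $\xi,\eta$ are $H$-invariant functionals on $\pi$ and on its contragredient. We view them as $H$-invariant distributions on $G/H$. They are the local spectral terms of relative trace formulas, and in general they are not functions.

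Over $\R$, Sekiguchi \cite{Se} singled out the nice symmetric pairs as those for which Harish-Chandra's theory should survive. Invariant eigendistributions on the tangent space $\q$ of a nice pair cannot have singular support \cite{Se,LS}, and Galina and Laurent \cite{GL} extended their $\dd$-module proof of local integrability to this setting. See also \cite{HJ,Har}.

Less has been proved over $p$-adic fields. Rader and Rallis \cite{RR} showed that relative characters are locally constant on the regular set and obtained a germ expansion. Local integrability was established for Galois pairs by Hakim \cite{Ha}, and for certain forms of $GL_{2n}/GL_n\times GL_n$ by Guo \cite{Gu} and Xue \cite{Xu}. (The recent work \cite{LXY,Ge} on van Dijk's conjecture concerns a different property, also called regularity, namely the symmetry of invariant distributions.)

Our aim is to prove both parts of the regularity theorem for every nice symmetric space over every $F$.

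\subsection*{Nice symmetric spaces}
Fix an embedding of fields $F\subset\C$ and a Cartan subspace $\fa$ of $\p=\q\otimes_F\C$. Let $R\subset\fa^*$ be the set of indivisible restricted roots, and write $m_\alpha$ for the dimension of a restricted root space. The pair $(\g,\sigma)$ is \emph{nice} if
\begin{equation}\label{eq:nice}
k_\alpha:=\tfrac12(m_\alpha+m_{2\alpha})\le 1\qquad\text{for all }\alpha\in R.
\end{equation}
Over $\C$ the irreducible nice pairs are the diagonal pairs, six exceptional pairs, and
\[
(\mathfrak{sl}_n,\mathfrak{so}_n),\quad (\mathfrak{sl}_{2n},\mathfrak{s}(\mathfrak{gl}_n\times\mathfrak{gl}_n)),\quad
(\mathfrak{sp}_{2n},\mathfrak{gl}_n),\quad (\mathfrak{so}_{2n+j},\mathfrak{so}_{n+j}\times\mathfrak{so}_n)
\]
with $0\le j\le2$.

Let $l$ be the dimension of the centraliser of $\fa$ in $\g\otimes_F\C$. For $x\in\q$, let $D(x)$ be the coefficient of $t^l$ in $\det(t-\ad x)$. For $x=gH\in G/H$, put $\bar x=g\sigma(g)^{-1}$ and let $D(x)$ be the coefficient of $t^l$ in $\det(t+1-\Ad\bar x)$. In either case the \emph{regular set} is $(D\neq0)$, and we set
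\[
J=|D|^{1/4}.
\]
For a diagonal pair, $J$ is Harish-Chandra's normalising factor. Finally, let $\cox$ be the largest Coxeter number of a component of $R$.

\begin{theorem}\label{thm:main}
{\rm (Corollary~\ref{cor:Lp} and Theorems~\ref{thm:real} and~\ref{thm:padic}.)}
Let $\Theta$ be a relative character of a nice symmetric space $G/H$. Then:
\begin{enumerate}
\item $\Theta$ is a locally integrable function, which on the regular set is analytic if $F=\R$ and locally constant otherwise;
\item $J\Theta$ is locally bounded on $G/H$;
\item $\Theta$ is locally in $L^p$ for $1\le p<1+2/\cox$.
\end{enumerate}
\end{theorem}

Since $H$ may be shrunk, functionals that transform by characters of finite order are allowed. There is also a version for the tangent space, which applies in particular to Fourier transforms of orbital integrals.

\begin{theorem}\label{thm:tangent}
{\rm (Corollary~\ref{cor:Lp} and Theorems~\ref{thm:real} and~\ref{thm:padic}.)}
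For a nice pair, the conclusions of Theorem~\ref{thm:main} hold for:
\begin{enumerate}
\item when $F=\R$, any distribution on an open subset of $\q$ that is killed by $\h$ and by an ideal of finite codimension in $(\Sym\p)^{\h}$;
\item when $F$ is $p$-adic, the Fourier transform of any $H$-invariant distribution on $\q$ on whose support the invariant polynomials are bounded.
\end{enumerate}
\end{theorem}

In case (1) we claim no novelty for local integrability, for which see \cite{GL}. To our knowledge, $p$-adic local integrability was not known for general nice pairs, and neither was the bound on $J\Theta$ over any local field. For groups, $L^p$ estimates for characters are studied in \cite{GGH}. Condition \eqref{eq:nice} is optimal in the following sense: every complex pair that violates it has a real form for which Theorem~\ref{thm:tangent} fails (Proposition~\ref{prop:sharp}).

\subsection*{Radial parts and exponents}
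Over $\R$, Harish-Chandra's bound comes from the fact that radial parts have constant coefficients after conjugation by $J$. This is lost as soon as some $k_\alpha$ equals $\frac12$. Our substitute is the main idea of Bellamy, Levasseur, Nevins and Stafford \cite{BLNS}. The radial parts form a spherical Cherednik algebra $A_k$, whose parameter is read off from the rank one slices, and this description is compatible with passing to a slice. We use $A_k$ to turn the rank one condition \eqref{eq:nice} into a sharp bound on exponents in every rank.

The outcome can be phrased as an inequality. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $e,f\in\q$ and $h\in\h$. If $\g$ is semisimple, let $Q(e)$ be the trace of $1-\frac12\ad h$ on the centraliser $\q^f$.

\begin{theorem}\label{thm:introQ}
{\rm (Theorem~\ref{thm:Q}.)} If $(\g,\sigma)$ is nice and $\g$ is semisimple, then $2Q(e)\ge\dim\q+\dim\fa$ for every nilpotent $e\in\q$.
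\end{theorem}

Sekiguchi \cite{Se} proved that $2Q(e)>\dim\q$ for distinguished $e$, and his result underlies the theorem from \cite{LS} that we use. The extra term $\dim\fa$ is exactly what the bound on $J\Theta$ requires. As the inequality is algebraic, it also carries the information from $A_k$ over to $p$-adic fields.

The analytic part of the proof is an induction on transversal slices. Over $\R$ it uses weighted Euler fields, in the tradition of \cite{HC1,Se,GL}. Over $p$-adic fields it uses the method of Howe \cite{Ho}, as developed in \cite{HC2,RR}.

\section{An indicial polynomial for spherical Cherednik algebras}\label{sec:cher}

This section produces a polynomial equation for the Euler element of $A_k$, modulo invariants of positive degree, and locates its roots.

Let $R\subset\fa^*$ be any reduced root system, not necessarily spanning $\fa^*$. Write $W$ for its Weyl group and $R_+$ for a set of positive roots, and put $N=|R_+|$ and $\Pi=\prod_{\alpha\in R_+}\alpha$. For a $W$-invariant function $k$ on $R$, set
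\[
|k|=\sum_{\alpha\in R_+}k_\alpha,\qquad z_k=\sum_{\alpha\in R_+}k_\alpha s_\alpha,\qquad
T_y=\partial_y+\sum_{\alpha\in R_+}k_\alpha\frac{\alpha(y)}{\alpha}(1-s_\alpha)\quad(y\in\fa).
\]
The rational Cherednik algebra $\bH_k\subset\dd(\fa_\reg)\rtimes W$ is generated by $\C[\fa]$, $W$ and the $T_y$. By \cite[Theorem~1.3]{EG}, multiplication identifies it with $\C[\fa]\otimes\C W\otimes\Sym\fa$.

Let $\be\in\C W$ be the trivial idempotent. We regard $A_k=\be\bH_k\be$ as an algebra of differential operators on $\fc=\fa/W$. For the order filtration, $\gr A_k=\C[\fa\times\fa^*]^W$. If $\{x_i\}$ and $\{y_i\}$ are dual bases, then the Euler field $E$ of $\fa$ satisfies
\begin{equation}\label{eq:euler}
E+|k|=\sum_i x_iT_{y_i}+z_k .
\end{equation}

For $p\in(\Sym\fa)^W$, let $L_k(p)$ be the differential operator with $p(T)\be=L_k(p)\be$. Suppose that $k'$ is obtained from $k$ by changing $k_\alpha$ to $1-k_\alpha$ on a $W$-stable subset $O\subseteq R$. Then
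\begin{equation}\label{eq:gauge}
L_k(p)\circ g=g\circ L_{k'}(p),\qquad\text{where } g=\prod_{\alpha\in O\cap R_+}\alpha^{1-2k_\alpha}.
\end{equation}
This is standard; compare \cite{He}. For the Laplacian $\Delta_k$, it holds because conjugation by $\prod\alpha^{k_\alpha}$ gives the Calogero--Moser operator, which depends only on the numbers $k_\alpha(k_\alpha-1)$. The general case follows since $2^m m!\,L_k(p)=\ad(\Delta_k)^m(p)$ for $p$ homogeneous of degree $m$, where on the right $p$ is viewed as a function on $\fa$.

\begin{lemma}\label{lem:positive}
Assume that $k$ takes values in $\{\frac12,1\}$. On the homogeneous polynomials $\C[\fa]_d$ of degree $d$, the operator $d+z_k$ is diagonalisable with non-negative real eigenvalues. If $0$ is an eigenvalue, then $k\equiv1$ and $d=N$.
\end{lemma}

\begin{proof}
As $z_k$ is central in $\C W$, it acts by a scalar on each irreducible representation.

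Suppose first that $k\equiv1$. Let $\lambda$ be an irreducible representation of $W$, on which $z_1$ acts by $\omega$. It is enough to treat the least $d$ such that $\lambda$ occurs in $\C[\fa]_d$. Since $\lambda$ is self-dual, the standard $\bH_1$-module $M=\C[\fa]\otimes\lambda$ has a $W$-invariant vector $v\ne0$ of degree $d$, and none of smaller degree. Therefore $p(T)v=0$ for all $p\in(\Sym\fa)^W_+$.

The localisation $M[\Pi^{-1}]$ is a $\dd(\fa_\reg)\rtimes W$-module, on which $\partial_y$ acts by
\[
\nabla_y=\partial_y\otimes1+\sum_{\alpha\in R_+}\frac{\alpha(y)}{\alpha}\otimes(s_\alpha-1).
\]
Hence $w=\Pi v$ satisfies $Ew=(d+\omega)w$. By \eqref{eq:gauge} we have $L_1(p)=\Pi^{-1}\partial(p)\Pi$, so $w$ is killed by $\partial(p)$ for all $p\in(\Sym\fa)^W_+$. The coinvariant algebra vanishes above degree $N$, so $w$ is killed by every monomial $\partial^\gamma$ with $|\gamma|=N+1$. The operator $E(E-1)\cdots(E-N)$ is a linear combination of the corresponding $x^\gamma\partial^\gamma$. Thus $d+\omega\in\{0,1,\dots,N\}$.

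If $d+\omega=0$, then $\nabla_yw$ is killed by the same monomials and has $E$-weight $-1$, so it is zero. This says that
\[
\partial_yv+\sum_{\alpha\in R_+}\frac{\alpha(y)}{\alpha}(1\otimes s_\alpha)v=0\qquad\text{for all }y\in\fa .
\]
Taking residues shows that each $\alpha$ divides $v$, whence $d\ge N$. As $\omega\ge-N$, we conclude that $d=N$ and that $\lambda$ is the sign representation.

In general, the roots with $k_\alpha=1$ form a root system. If $z'$ is the sum of its reflections, then $d+z_k=\frac12(d+z_1)+\frac12(d+z')$. The two summands commute, and both have non-negative eigenvalues by the case just treated. So $0$ can occur only for $d=N$ and on the sign representation. There the eigenvalue is $N-|k|$, which vanishes only if $k\equiv1$.
\end{proof}

\begin{proposition}\label{prop:indicial}
Assume that $k$ takes values in $\{\frac12,1\}$. There is a monic polynomial $\beta$, all of whose roots are real and non-negative, such that
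\[
\beta(E+|k|)\in\C[\fa]^W_+\,A_k .
\]
Moreover, $0$ is at most a simple root of $\beta$, and it is a root only if $k\equiv1$.
\end{proposition}

\begin{proof}
Let $I\subset\C[\fa]$ be the ideal of the origin. For $f\in\C[\fa]_d$ and $a\in\bH_k$, equation \eqref{eq:euler} gives
\[
(E+|k|)fa=f(d+E+|k|)a\equiv f(d+z_k)a\pmod{I^{d+1}\bH_k}.
\]
So left multiplication by $E+|k|$ acts on
\[
\be I^d\bH_k/\be I^{d+1}\bH_k\cong(\C[\fa]_d\otimes\C W)^W\otimes\Sym\fa
\]
as $d+z_k$ on the factor $\C W$. On diagonal invariants $1\otimes s_\alpha$ and $s_\alpha\otimes1$ agree. Therefore this operator is killed by the minimal polynomial $\beta_d$ of $d+z_k$ on $\C[\fa]_d$.

Put $\beta=\beta_0\cdots\beta_N$. Then $\beta(E+|k|)\be\in\be I^{N+1}\bH_k\be$, and $I^{N+1}\subseteq\C[\fa]^W_+\C[\fa]$. The assertions about the roots follow from Lemma~\ref{lem:positive}.
\end{proof}

\begin{example}
In rank one, $\beta(t)=(t-k)(t-1+k)$ and $\beta(E+k)=x^2\Delta_k$. For $k>0$, both roots are non-negative precisely when \eqref{eq:nice} holds.
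\end{example}

\section{Background on symmetric pairs}\label{sec:background}

Here we record the results on radial parts and slices that will be needed. General references for the geometry are \cite{KR,Ri,AG}. \emph{Until Section~\ref{sec:sharp}, all pairs are assumed to be nice.}

\begin{notation}
Fix a non-degenerate symmetric form on $\g$ that is invariant under $G$ and $\sigma$, and use it to identify $\q$ with $\q^*$. Write $\q=\fz\oplus\q'$, where $\fz$ is central in $\g$ and $\q'=\q\cap[\g,\g]$. Put $n=\dim\q'$ and let $r$ be the rank of $R$, so that
\[
n=r+2|k| .
\]
The function $J$ on $\q$ is constant along $\fz$ and homogeneous of degree $|k|$. Let $\cN\subseteq\q'$ be the nilpotent cone and let $\eu$ be the Euler field of $\q'$.

Set $\fk=\h\otimes_F\C$ and $\p'=\q'\otimes_F\C$. Let $K$ be the connected complex group corresponding to $\fk$, and let $\tau:\fk\to\dd(\p)$ be the infinitesimal action. We write $\chi:\p\to\p/\!/K=\fc$ for the quotient map, which is defined over $F$. Distributions are always understood as generalised functions.
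\end{notation}

\subsection*{The radial parts map}
The action of $\dd(\p)^K$ on $\C[\p]^K=\C[\fc]$ defines a homomorphism $\rad:\dd(\p)^K\to\dd(\fc)$.

\begin{theorem}\label{thm:rad}
{\rm(1)} {\rm\cite[Theorems~1.2 and~1.3 and Section~8]{BLNS}} The image of $\rad$ is $A_k$, with $k$ as in \eqref{eq:nice}, and $\rad\partial(p)=L_k(p|_\fa)$ for $p\in(\Sym\p)^K$. This does not require the pair to be nice.

{\rm(2)} {\rm\cite[Theorem~A]{LS}} An operator in $\dd(\p)$ that kills $\C[\p]^K$ lies in $\dd(\p)\tau(\fk)$.
\end{theorem}

\begin{remark}\label{rem:symbol}
On principal symbols, $\rad$ is restriction from $\p\times\p$ to $\fa\times\fa$. Indeed, the value of a symbol on $df$ is given by an iterated commutator with $f$, and at a regular point of $\fa$ the gradients of the invariant polynomials fill out $\fa$.
\end{remark}

\subsection*{Slices}
Let $X$ be either $\q$ or $G/H$. Suppose that an immersion $\iota:Y\to X$ is transversal to the $H$-orbit through $\iota(y_0)$. For a suitable subspace $\fm\subseteq\h$, the map $(m,y)\mapsto\exp(m)\iota(y)$ is then an analytic chart near $(0,y_0)$. In this chart a locally invariant distribution $T$ has the form $1\otimes\iota^*T$. Consequently local integrability, and local bounds by invariant functions, can be checked on $Y$.

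Call $b\in G/H$ semisimple if $\bar b$ is. For a semisimple point $b\in X$, let $\g_b=\h_b\oplus\q_b$ be the centraliser of $b$, respectively $\bar b$. Let $G_b$ be the corresponding connected reductive group and let $H_b$ be the stabiliser of $b$ in $H\cap G_b$. Objects attached to this new pair carry a subscript $b$. For $y\in\q_b$ set
\[
\iota_b(y)=b+y\quad(X=\q),\qquad\qquad\iota_b(y)=\exp(y)\,b\quad(X=G/H).
\]
In the second case $\overline{\iota_b(y)}=\bar b\exp(2y)$. By the Jordan decomposition, every $x\in X$ can be written uniquely as $\iota_b(e)$ with $b$ semisimple and $e\in\cN_b$.

\begin{lemma}\label{lem:slice}
{\rm(1)} The pair $(\g_b,\sigma)$ is nice, and $R_b$ is a subsystem of $R$.

{\rm(2)} The conormal space at $b$ to the orbit $Hb$ is $\q_b$.

{\rm(3)} On the set of $y\in\q_b$ with $\chi_b(y)$ sufficiently small, $\iota_b$ is an $H_b$-equivariant immersion transversal to the $H$-orbits, and $(J\circ\iota_b)/J_b$ is bounded above and below by positive constants.
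\end{lemma}

\begin{proof}
Up to conjugacy under $K$ we have $b\in\fa$, respectively $\bar b\in\exp\fa$; see \cite{KR,Ri}. So the complexification of $\g_b$ is the sum of the centraliser of $\fa$ and some restricted root spaces. This gives (1).

The conormal space to the orbit at any point $x$ is the centraliser in $\q$ of $x$, respectively $\bar x$, which gives (2). If $\chi_b(y)$ is small, then so are the eigenvalues of $y$ in a faithful representation. The conormal space at $\iota_b(y)$ is then the centraliser of $y$ in $\q_b$. For $\xi$ in this space and $v\in\q_b$ we have $\langle\xi,d\iota_b(v)\rangle=\langle\xi,v\rangle$, so $\iota_b$ is transversal. The comparison of $J$ with $J_b$ follows by factoring the determinant defining $D$ over $\g=\g_b\oplus\g_b^\perp$.
\end{proof}

\begin{notation}\label{not:slodowy}
Let $e\in\cN$. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\h$ and $f\in\q'$, taking $h=f=0$ if $e=0$. Let $\gamma_e$ be the cocharacter with differential $h$. Choose a basis $\{v_i\}$ of $(\q')^f$ with $[h,v_i]=-\lambda_iv_i$, and set
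\[
\cS=e+(\q')^f,\qquad w_i=1+\tfrac12\lambda_i,\qquad Q(e)=\sum_iw_i,\qquad \cE=\sum_iw_iy_i\partial_{y_i},
\]
where the $y_i$ are the coordinates on $\cS$ centred at $e$.

For $t=a^2$ with $\gamma_e(a)\in H$ (and $a>0$ if $F=\R$), put $t\star y=t\,\gamma_e(a)^{-1}y$. This map preserves $\cS$ and multiplies $|y_i|$ by $|t|^{w_i}$. Its Jacobian is $|t|^{Q(e)}$, and $J(t\star y)=|t|^{|k|}J(y)$. Since $\q'=[\h,e]\oplus(\q')^f$, the slice $\fz\times\cS$ is transversal to the orbits at $e$, and therefore everywhere. When invariant distributions are restricted to it, dilation of $\q'$ by $t$ becomes $t\,\star$ and, if $F=\R$, the operator $\eu$ becomes $\cE$.
\end{notation}

\begin{remark}\label{rem:induction}
Define the \emph{depth} of $x=\iota_b(e)$ to be the pair $(\dim\g_b,\ \operatorname{codim}Hx)$,ordered lexicographically. It equals the depth of $e$ as a point of $\q_b$. Our inductions will be on depth, over all nice pairs at once. They rest on the following fact: \emph{every point of $\fz\times(\cS\smallsetminus\{e\})$ has smaller depth than $e$.}

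To see this, let $e\ne y\in\cS$. If $y$ is not nilpotent, its semisimple part has a proper centraliser. If $y$ is nilpotent, then $Ky$ is stable under $\star$, so $e\in\overline{Ky}$. But $Ke\cap\cS$ is stable under $\star$ and has $e$ as an isolated point, so it equals $\{e\}$. Hence $\dim Ky>\dim Ke$.
\end{remark}

\section{An inequality for nilpotent orbits}\label{sec:ineq}

We now lift Proposition~\ref{prop:indicial} to $\p$ and deduce Theorem~\ref{thm:introQ}. Assume that $\q'\ne0$, and let $p_1,\dots,p_r$ be homogeneous generators of $\C[\p']^K$, defined over $F$. By Theorem~\ref{thm:rad} and Proposition~\ref{prop:indicial}, both applied to $\p'$, there exist $d_i\in\dd(\p')^K$ such that
\begin{equation}\label{eq:key}
\beta(\eu+|k|)\equiv\sum_{i=1}^rp_id_i\qquad\text{modulo }\bigl(\dd(\p')\tau(\fk)\bigr)^K .
\end{equation}

\begin{theorem}\label{thm:Q}
For every $e\in\cN$ one has $Q(e)\ge|k|+r=\frac12(n+r)$. If equality holds, then the orbit $He$ is open in $\cN$.
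\end{theorem}

\begin{proof}
We may assume that $\q=\q'$. We first show that the inequality holds, and that equality forces $k\equiv1$. For this we may take $F=\R$. Indeed, replacing $\g$ by the real Lie algebra underlying $\g\otimes_F\C$ doubles each of $Q(e)$, $|k|$ and $r$, and does not change the values of $k$.

Choose a common multiple $m$ of the degrees of the $p_i$ and set
\[
\rho=\Bigl(\sum_ip_i^{2m/\deg p_i}\Bigr)^{1/2m}.
\]
This is an invariant function on $\q$, homogeneous of degree one. Let $s_0$ be the infimum of the real numbers $s$ for which $\rho^s$ is locally integrable. On $\cS$ we have $\rho(t\star y)=t\rho(y)$, so integrability at $e$ requires $s>-Q(e)$. Hence
\begin{equation}\label{eq:s0}
s_0\ge-Q(e).
\end{equation}

By \cite{At}, $\rho^s$ extends to a meromorphic family of distributions. If $\phi\ge0$ is a test function with $\phi(0)>0$, then by homogeneity $s_0$ is the abscissa of convergence of $\int\rho^s\phi$. Landau's theorem on Laplace transforms of positive measures shows that $s_0$ is a pole. Let $\nu\ne0$ be the leading Laurent coefficient of $\rho^s$ at $s_0$. It is killed by $\tau(\fk)$ and satisfies $\eu\,\nu=s_0\nu$. Since $|p_i|\le\rho^{\deg p_i}$, the family $p_i\rho^s$ is holomorphic at $s_0$, and so $p_i\nu=0$.

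Write $\dd=\dd(\p)$. We have $\tau(\fk)\dd\subseteq\dd\tau(\fk)+[\tau(\fk),\dd]$, and applying the Reynolds operator gives $(\tau(\fk)\dd)^K\subseteq\dd\tau(\fk)$. Formal transposition sends $\tau(y)$ to $-\tau(y)$ and $\eu$ to $-\eu-n$. So the transpose of \eqref{eq:key}, applied to $\nu$, reads
\[
\beta(-s_0-n+|k|)\,\nu=\sum_id_i^{\,t}p_i\nu=0 .
\]
Thus $-s_0-|k|-r$ is a root of $\beta$, and is therefore non-negative. With \eqref{eq:s0}, this proves that $Q(e)\ge|k|+r$. In the case of equality we get $\beta(0)=0$, so $k\equiv1$.

Return to an arbitrary $F$ and assume equality. As $k\equiv1$, the complexified pair is a product of diagonal and trivial pairs; see the tables in \cite[Appendix~B]{BLNS}. Hence $\sum_i(\lambda_i+1)=n$, and so $2Q(e)=n+\dim\cS$. It follows that $\dim\cS=r$, so that $Ke$ has the largest possible dimension. There are only finitely many nilpotent $K$-orbits, so $Ke$ is open in the nilpotent cone. Finally, $He$ is open in the set of its $F$-points.
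\end{proof}

\begin{corollary}\label{cor:Lp}
On both $\q$ and $G/H$, the function $J^{-1}$ is locally in $L^p$ for $1\le p<1+2/\cox$.
\end{corollary}

\begin{proof}
For $v$ in the real span of $R$ one has $\sum_{\alpha\in R}(\alpha,v)^2/(\alpha,\alpha)\le\cox\,(v,v)$. Taking the trace over the span of a subsystem $R'$ gives $|R'|\le\cox\operatorname{rank}R'$. So every pair that arises by taking slices satisfies $2|k|\le\cox\, r$.

We argue by induction on depth. By Lemma~\ref{lem:slice}, it suffices to work near a nilpotent point $e$ of a tangent space with $\q'\ne0$, and then on the slice $\cS$. By Remark~\ref{rem:induction}, $J^{-p}$ is locally integrable on $\cS\smallsetminus\{e\}$. Fix $t$ with $|t|<1$, and let $B$ be a relatively compact fundamental domain for $t\,\star$ on $\cS\smallsetminus\{e\}$. Then
\[
\int_{t^j\star B}J^{-p}=|t|^{j(Q(e)-p|k|)}\int_BJ^{-p}.
\]
The sum over $j\ge0$ converges, because $p|k|<|k|+r\le Q(e)$.
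\end{proof}

\begin{definition}
A distribution on $X$ is \emph{moderate at $x$} if, near $x$, it is given by a function $\phi$ for which $J\phi$ is bounded.
\end{definition}

By Corollary~\ref{cor:Lp}, such a function lies in $L^p$ near $x$ for $p<1+2/\cox$. It therefore remains to prove that the distributions in Theorems~\ref{thm:main} and~\ref{thm:tangent} are moderate everywhere, and are analytic or locally constant on the regular set.

\section{The regularity theorem: the real case}\label{sec:real}

In this section $F=\R$, and a germ of a distribution is called invariant if it is killed by $\h$. The restriction of an eigendistribution to a slice need not be an eigendistribution, so we work with a larger class.

\begin{definition}\label{def:adm}
An invariant germ $T$ at $x=\iota_b(e)\in X$ is \emph{admissible} if it is killed by finitely many differential operators $L_j$ with the following two properties.
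\begin{enumerate}
\item They are analytic and $H^\circ$-invariant on an $H^\circ$-stable open neighbourhood of $b$. (Such a neighbourhood contains $x$.)
\item Their principal symbols at $b$ have no common non-zero root in a Cartan subspace of the complexified conormal space $\p_b$.
\end{enumerate}
\end{definition}

The distributions in Theorem~\ref{thm:tangent}(1) are admissible at every point, since they are killed by a monic polynomial in each homogeneous generator of $(\Sym\p)^K$. Similarly, a relative character is killed by a monic polynomial in each generator of the centre of $U(\g)$. The symbols of these operators vanish simultaneously only on nilpotent covectors, so relative characters are admissible too.

\begin{theorem}\label{thm:real}
An admissible germ at $x$ is moderate at $x$. If $x$ is regular, it is analytic.
\end{theorem}

The plan is to show that the restriction of an admissible germ to a slice generates a module over the spherical algebra of the slice that is finite over the invariant functions. Equation \eqref{eq:key} then becomes a Fuchsian system along the rays of $\cS$. For modules over $\bH_k$, the analogous finiteness condition is the one used in \cite{BE} to define restriction functors.

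\subsection*{Descent to a slice}

\begin{lemma}\label{lem:analytic}
Let $d$ be the germ at $x\in\q$ of an analytic differential operator. If $d$ kills $\C[\p]^K$, then it kills every invariant germ of a distribution at $x$.
\end{lemma}

\begin{proof}
Let $m$ be the order of $d$. An operator of order at most $m$ kills $\C[\p]^K$ as soon as it kills the monomials of degree at most $m$ in a set of generators. The polynomial operators with this property therefore form the kernel of a map between free $\C[\p]$-modules of finite rank. The ring of analytic germs at $x$ is flat over $\C[\p]$, so $d$ is a combination of such operators with analytic coefficients. Now apply Theorem~\ref{thm:rad}(2).
\end{proof}

Let $\cO$ be the ring of germs of holomorphic functions at $0\in\fc$, and put $\cA=\cO A_k$ inside the germs of differential operators on $\fc$. Since $A_k$ is closed under commutators with the coordinates of $\fc$, the Leibniz rule shows that $\cA$ is a ring. By flatness,
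\[
\gr\cA=\cO\otimes_{\C[\fc]}\C[\fa\times\fa^*]^W .
\]
For $e\in\cN$, let $\sum g_i\rad(d_i)\in\cA$ act on invariant germs at $e$ by $\sum(g_i\circ\chi)d_i$. By Theorem~\ref{thm:rad}(1) and Lemma~\ref{lem:analytic}, this is a well-defined action of the ring $\cA$.

\begin{proposition}\label{prop:descent}
Let $b\in X$ be semisimple and let $L_j$ be as in Definition~\ref{def:adm}. There is a neighbourhood $\Omega$ of $0$ in $\q_b$ with the following property. If $e\in\Omega\cap\cN_b$ and $T$ is an invariant germ at $\iota_b(e)$ killed by the $L_j$, then $\cA_b\cdot\iota_b^*T$ is a finitely generated $\cO_b$-module.
\end{proposition}

\begin{proof}
Let $L$ be one of the $L_j$, of order $m$. Choose a complement $\fm$ to $\h_b$ in $\h$ and write $L$ in the chart $\fm\times\q_b$. Discard the terms that involve derivatives along $\fm$, and restrict to $0\times\q_b$. This gives an analytic operator $L^\flat$ near $0\in\q_b$ with $\iota_b^*(LT)=L^\flat\iota_b^*T$ for all invariant $T$. Its symbol of order $m$ at $0$ is the restriction to $\p_b$ of the symbol of $L$ at $b$, and this is $K_b$-invariant.

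The map $H^\circ\times_{H_b^\circ}\q_b\to X$ is a local isomorphism at the base point. So each $f\in\C[\p_b]^{K_b}$ is the restriction of an invariant analytic germ at $b$, and hence $L^\flat f$ is an $\h_b$-invariant analytic germ at $0$. By restricting to a Cartan subspace, one sees that such a germ belongs to $\cO_b$. Thus $L^\flat$ induces an element $\ell$ of the free $\cO_b$-module $\mathcal{M}$ of differential operators on $\fc_b$ of order at most $m$.

Expand $L^\flat=\sum_{i\ge0}L^{(i)}$, where the coefficients of $L^{(i)}$ are homogeneous of degree $i$. Let $\natural$ denote the Reynolds operator of $K_b$. Evaluating on invariant polynomials shows that
\[
\ell=\sum_{i\ge0}\rad\bigl(L^{(i)\natural}\bigr)
\]
in the adic topology of $\mathcal{M}$. By Krull's theorem, every submodule of $\mathcal{M}$ is closed. Therefore $\ell-\rad(L^{(0)\natural})$ is a finite $\cO_b$-linear combination of the $\rad(L^{(i)\natural})$ with $i>0$. In particular $\ell\in\cA_b$. By Remark~\ref{rem:symbol}, the symbol of $\ell$ on $0\times\fa$ is the restriction to $\fa$ of the symbol of $L$ at $b$. By Lemma~\ref{lem:analytic}, $\ell$ and $L^\flat$ act in the same way on invariant germs at nilpotent points near $0$.

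Doing this for each $L_j$, we obtain elements $\ell_j\in\cA_b$ that kill $\iota_b^*T$. Let $P$ be the quotient of $\gr\cA_b$ by their symbols. Modulo the maximal ideal of $\cO_b$, the algebra $P$ is supported at the origin of $(\fa\times\fa^*)/W_b$, and so is finite dimensional. Each graded piece of $P$ is finitely generated over $\cO_b$, so by Nakayama's Lemma almost all of them vanish. Hence $\cA_b/\sum_j\cA_b\ell_j$ is finitely generated over $\cO_b$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:real}}
We use induction on the depth of $x=\iota_b(e)$. Translating by $\gamma_e(a)$ for a small $a>0$, we may assume that $e\in\Omega$. By Lemma~\ref{lem:slice} and Proposition~\ref{prop:descent}, we may then replace $\g$ by $\g_b$. So $T$ is now a germ at $e\in\cN$, and $M=\cA T$ is generated over $\cO$ by germs $T_1=T,T_2,\dots,T_s$.

If $\q'=0$, which is the case when $x$ is regular, then $\cA$ contains all the constant vector fields. Thus each first derivative of the vector $(T_i)$ equals an analytic matrix times $(T_i)$, and so $T$ is analytic. Assume from now on that $\q'\ne0$.

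\smallskip
\emph{Step 1: a first order system.} By \eqref{eq:key}, we have $\beta(\eu+|k|)T_i\in\sum_jp_jM$. Let $U$ be the column vector with entries $(\eu+|k|)^jT_i$, for $0\le j<\deg\beta$. On a neighbourhood of $e$ in $\fz\times\cS$ it satisfies
\begin{equation}\label{eq:system}
(\cE+|k|)U=(C+B)U .
\end{equation}
Here $C$ is a constant matrix with $\beta(C)=0$, and the entries of $B$ lie in $\sum_jp_j\cO$. By Proposition~\ref{prop:indicial}, the eigenvalues of $C$ are non-negative and $t^C$ is bounded for $0<t\le1$.

Let $u$ be an entry of $U$ and let $p$ be a homogeneous generator of $(\Sym\p)^K$. Since $M$ is a noetherian $\cO$-module, $u$ is killed by an operator $\partial(p)^m+\sum_{j<m}g_j\partial(p)^j$ with $g_j\in\cO$. These operators are defined on the preimage under $\chi$ of a neighbourhood of $0$. So $u$ is admissible at every point near $e$. By Remark~\ref{rem:induction} and induction, near $e$ the vector $U$ is moderate at all points of $\fz\times(\cS\smallsetminus\{e\})$ and is analytic on the regular set. Write $\Phi$ for the resulting function.

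\smallskip
\emph{Step 2: the bound.} Use coordinates $(z,y)$ on $\fz\times\cS$. For small $\epsilon>0$, the function $J\Phi$ is bounded on the compact set $\Sigma=\{\|z\|\le\epsilon,\ \|y\|=\epsilon\}$. For a regular point $(z,y)\in\Sigma$, put $\psi(t)=(J\Phi)(z,t\star y)$. Then \eqref{eq:system} gives
\[
t\psi'(t)=\bigl(C+B(z,t\star y)\bigr)\psi(t),
\]
and hence
\[
\psi(t)=t^C\psi(1)-\int_t^1(t/s)^C\,B(z,s\star y)\,\psi(s)\,\frac{ds}{s}.
\]
The $p_j$ are homogeneous of positive degree, so $\|B(z,s\star y)\|=O(s)$ uniformly on $\Sigma$. Gr\"onwall's inequality now gives $\|\psi(t)\|\le c\,\|\psi(1)\|$ for $0<t\le1$, with $c$ independent of $(z,y)$. Thus $J\Phi$ is bounded near $e$. By Corollary~\ref{cor:Lp}, $\Phi$ is integrable near $e$.

\smallskip
\emph{Step 3: there is no singular part.} Choose a smooth function $\theta$ on $\cS$ that is $0$ near $e$ and $1$ outside a compact set, and put $\theta_t(y)=\theta(t^{-1}\star y)$. Since $\theta_t\Phi=\theta_tU$, we have
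\[
(\cE+|k|-C-B)(\theta_t\Phi)=(\cE\theta_t)\Phi .
\]
The functions $\cE\theta_t$ are uniformly bounded, and their supports shrink to $e$ as $t\to0$. By dominated convergence, $\Phi$ satisfies \eqref{eq:system} as a distribution on a full neighbourhood of $e$.

So $U-\Phi$ is a solution of \eqref{eq:system} supported on $\fz\times\{e\}$. Locally it is a finite sum $\sum_\gamma v_\gamma(z)\otimes\partial_y^\gamma\delta(y)$. Suppose that it is non-zero, and choose $\gamma$ with $v_\gamma\ne0$ and $|\gamma|$ maximal. As $B$ vanishes at $y=0$, comparing the coefficients of $\partial_y^\gamma\delta$ gives
\[
Cv_\gamma=\Bigl(|k|-Q(e)-\sum_iw_i\gamma_i\Bigr)v_\gamma .
\]
The scalar on the right is negative by Theorem~\ref{thm:Q}, whereas $C$ has no negative eigenvalue. This contradiction shows that $U=\Phi$, so $T$ is moderate at $e$.\qed

\section{The regularity theorem: the $p$-adic case}\label{sec:padic}

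Now let $F$ be $p$-adic, with ring of integers $\mathfrak{o}$ and uniformiser $\varpi$. Differential equations are replaced by a condition on the wave front set of Heifetz \cite{Hf}. Recall that $(x,\xi)\notin\WF(T)$ if, for all test functions $\phi$ supported near $x$, the Fourier transform of $\phi T$ vanishes far out in a fixed conic neighbourhood of $\xi$. This does not depend on the choice of analytic coordinates. We regard the cotangent spaces of $X$ as subspaces of $\g$.

\begin{definition}
An $H$-invariant distribution on $X$ is \emph{admissible} if every covector in its wave front set is nilpotent.
\end{definition}

Aizenbud, Gourevitch and Sayag \cite{AGS} proved that if a distribution on $G$ is finite under the Bernstein centre, then its wave front set at every point lies in the nilpotent cone. So relative characters are admissible. If $T$ is as in Theorem~\ref{thm:tangent}(2), then the Fourier transform of $\phi T$ is supported within a bounded distance of a set on which $\chi$ is bounded. The asymptotic directions of such a set are nilpotent, so $T$ is admissible as well.

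\begin{theorem}\label{thm:padic}
An admissible distribution is moderate at every point and is locally constant on the regular set.
\end{theorem}

\subsection*{Germ expansions}
The next two results are versions of Howe's finiteness theorem and germ expansion \cite{Ho,HC2}, which were carried over to symmetric spaces in \cite{RR}. The arguments are theirs in substance. We give proofs because we need the statements under a hypothesis on wave front sets alone.

Given a norm on $\q$, set $V_\epsilon=\{x\in\q:\operatorname{dist}(x,\cN)\le\epsilon\|x\|\}$. We write $S(A)$ for the value of a distribution $S$ on the characteristic function of $A$.

\begin{lemma}\label{lem:howe}
There exist a lattice $\Lambda\subset\q$ and constants $\epsilon,c>0$ with the following property. Let $S$ be an $H$-invariant distribution such that $S(x+\Lambda)=0$ whenever $\|x\|\le c$ or $(x+\Lambda)\cap V_\epsilon=\emptyset$. Then $S(x+\Lambda)=0$ for all $x\in\q$.
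\end{lemma}

\begin{proof}
Take a maximal split torus of the identity component of the algebraic group $G^\sigma$, and the Bruhat--Tits $\mathfrak{o}$-model at a special vertex of its apartment \cite{BT}. Choose a lattice $\Lambda\subset\q$ that is a module for this group scheme. Then $\Lambda$ is graded by the torus and is stable under the special parahoric subgroup. By the Iwasawa decomposition, the filtration of $\q$ defined by any $F$-cocharacter of $G^\sigma$ is also defined by one for which $\Lambda$ is graded. We use the norm with unit ball $\Lambda$.

Let $e\in\cN$ have norm one, and let $\q_+$ be the sum of the positive weight spaces of $\gamma_e$. Then $e\in\q_+\subseteq[\h,e]$. Choose a cocharacter that defines the same filtration as $\gamma_e$ and grades $\Lambda$. Let $g$ be its value at a positive power of $\varpi$, chosen so that $g\in H$. Setting $e'=ge$ and $\Lambda'=g\Lambda$, we get
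\[
\|e'\|<1\qquad\text{and}\qquad\Lambda\subseteq\Lambda'+\q_+\subseteq\Lambda'+[\h,e'] .
\]
Choose a decomposition $\q=[\h,e']\oplus Z$ that splits $\Lambda'$, with projection $\mathrm{pr}$ onto $Z$. Thus $\mathrm{pr}(\Lambda)\subseteq\Lambda'$. Let $H_0\subset H$ be a compact open subgroup preserving $\Lambda$ and $\Lambda'$.

By the implicit function theorem, for $y$ near $e'$ and $v$ near $0$ we can write $y+v=h_0y+z$ with $h_0\in H_0$, $z\in Z$ and
\[
z=\mathrm{pr}(v)+O\bigl((\|y-e'\|+\|v\|)\|v\|\bigr).
\]
Let $x=\mu x_0$, with $x_0$ near $e$ and $|\mu|$ large. Apply the last formula with $y=gx_0$ and $v\in\mu^{-1}\Lambda$. It gives $\mu z\in\Lambda'$, so that $gx+\Lambda$ is contained in
\[
A:=H_0\,gx+\Lambda' .
\]
Hence $A$ is a finite union of cosets of $\Lambda$, and its elements have norm less than $\|x\|$. It is also a finite disjoint union of $H$-translates of $x+\Lambda$. So $S(x+\Lambda)$ is a linear combination of values $S(x'+\Lambda)$ with $\|x'\|<\|x\|$.

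The nilpotent elements of norm one form a compact set. We can therefore choose $\epsilon$ and $c$ so that this conclusion holds for all $x\in V_\epsilon$ with $\|x\|>c$. The lemma follows by induction on $\|x\|$.
\end{proof}

Let $\mathcal{I}$ be the space of $H$-invariant distributions on $\q$ supported on $\cN$. It is finite dimensional, because $\cN$ is a finite union of $H$-orbits. Let $\cF$ be the space of Fourier transforms of elements of $\mathcal{I}$.

\begin{proposition}\label{prop:germ}
Let $u$ be an $H$-invariant distribution on $\q$ whose wave front set at $0$ lies in $\cN$. Then $u$ agrees near $0$ with an element of $\cF$.
\end{proposition}

\begin{proof}
Write $u=\widehat S$, and let $(\vartheta f)(x)=f(\varpi x)$ for $f\in C_c^\infty(\q)$. By hypothesis and compactness of the unit sphere, for each $\epsilon>0$ there is a lattice $\Lambda_1$ such that $S(x+\Lambda_1)=0$ for all large $x\notin V_\epsilon$. Enlarging $\Lambda_1$, we may assume that $S$ kills every $\Lambda_1$-invariant test function supported outside $V_\epsilon$. Consequently:
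\begin{itemize}
\item[$(*)$] Given $\epsilon>0$ and a lattice $\Lambda_0$, for $j\gg0$ the distribution $S\circ\vartheta^j$ kills all the $\Lambda_0$-invariant test functions supported outside $V_\epsilon$.
\end{itemize}

Let $\mathcal{C}$ be the quotient of $C_c^\infty(\q)$ by the span of the functions supported outside $\cN$ and the differences $f-{}^hf$ for $h\in H$. Then $\mathcal{C}^*=\mathcal{I}$, and $\vartheta$ acts invertibly on $\mathcal{C}$. Choose $f_1,\dots,f_s$ lifting a basis of $\mathcal{C}$, and define $\nu_j\in\mathcal{I}$ by $\nu_j(\vartheta^jf_i)=S(\vartheta^jf_i)$ for all $i$.

By $(*)$ and invariance, for every test function $f$ we have $\nu_j(\vartheta^jf)=S(\vartheta^jf)$ when $j\gg0$. Taking $f=\vartheta f_i$ shows that $\nu_j=\nu_{j+1}$ for $j\gg0$. Call this common value $\nu$.

Only finitely many cosets $x+\Lambda$ have $\|x\|\le c$. So for large $j$ the distribution $(S-\nu)\circ\vartheta^j$ satisfies the hypotheses of Lemma~\ref{lem:howe}. Thus $S-\nu$ kills every $\varpi^{-j}\Lambda$-invariant test function, which means that $u=\widehat\nu$ on the dual lattice.
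\end{proof}

\subsection*{Homogeneity}
The elements of $\cF$ are constant along $\fz$, and we view them as distributions on $\q'$. Assume that $\q'\ne0$. Fix $t=a^2$ with $|a|<1$, such that $\gamma_e(a)\in H$ for $e$ running over representatives of the nilpotent orbits. Define an operator $\Gamma$ on $\cF$ by
\[
(\Gamma\phi)(x)=|t|^{|k|}\phi(tx).
\]
The next lemma is the $p$-adic counterpart of Proposition~\ref{prop:indicial}.

\begin{lemma}\label{lem:bounded}
The powers $\Gamma^j$, for $j\ge0$, form a bounded set of operators.
\end{lemma}

\begin{proof}
Dilation by $t$ preserves each nilpotent orbit. Suppose that $\nu\in\mathcal{I}$ is supported on a closed invariant set in which $He$ is open. Near $e$, its restriction to $\cS$ is a multiple of the delta function at $e$. By Notation~\ref{not:slodowy}, the distribution $\nu(tx)-|t|^{-Q(e)}\nu(x)$ therefore vanishes near $He$.

Filter $\mathcal{I}$ by supports and take Fourier transforms. We find that the eigenvalues of $\Gamma$ are among the numbers
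\[
|t|^{|k|+Q(e)-n}=|t|^{Q(e)-|k|-r}.
\]
By Theorem~\ref{thm:Q} these are at most $1$, and the orbits giving the value $1$ are open in $\cN$. Let $\cF_0\subseteq\cF$ come from the distributions supported on the complement of those orbits. Then $\Gamma$ has spectral radius less than $1$ on $\cF_0$ and acts as the identity on $\cF/\cF_0$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:padic}}
Let $T$ be admissible. We argue by induction on the depth of $x=\iota_b(e)$.

Let $u$ be $\iota_b^*T$ on the preimage under $\chi_b$ of a small compact open neighbourhood of $0$, extended by zero to $\q_b$. It is $H_b$-invariant. Near $b$ we have $T=1\otimes u$ in a chart, so Lemma~\ref{lem:slice}(2) shows that the wave front set of $u$ at $0$ lies in $\cN_b$. By Proposition~\ref{prop:germ}, $u$ agrees with an element of $\cF_b$ near $0$. By invariance, the same is true near $e$. If $x$ is regular then $\cN_b=0$ and $\cF_b$ consists of constants, so $T$ is constant near $x$.

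Otherwise, replace $\g$ by $\g_b$. We must show that each $\phi\in\cF$ is moderate at $e$, which we may take to be one of the chosen representatives. The elements of $\cF$ are admissible. So by Remark~\ref{rem:induction} and induction, on $\cS\smallsetminus\{e\}$ they are functions with $J\phi$ locally bounded. On this set,
\[
(J\phi)(t^j\star y)=J(y)\,(\Gamma^j\phi)(y).
\]
Let $y$ range over a compact fundamental domain for $t\,\star$. Since $\cF$ is finite dimensional, Lemma~\ref{lem:bounded} shows that $J\phi$ is bounded near $e$.

By Corollary~\ref{cor:Lp}, the function attached to $\phi$ is integrable near $e$. The distribution $\phi|_\cS$ differs from it by a multiple $m(\phi)\delta_e$ of the delta function. The linear form $m$ on $\cF$ satisfies
\[
m(\Gamma\phi)=|t|^{|k|-Q(e)}m(\phi),
\]
and $|t|^{|k|-Q(e)}>1$ by Theorem~\ref{thm:Q}. Lemma~\ref{lem:bounded} forces $m=0$, so $\phi$ is moderate at $e$.\qed

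\medskip
Together with Corollary~\ref{cor:Lp} and Theorem~\ref{thm:real}, this proves Theorems~\ref{thm:main} and~\ref{thm:tangent}.

\section{Symmetric pairs that are not nice}\label{sec:sharp}

We finish by showing that \eqref{eq:nice} cannot be replaced by a weaker condition on the complexified pair. That the theory breaks down for pairs that are not nice goes back to \cite{Se}. The following explicit form of the failure comes from the second root $1-k$ of the rank one indicial polynomial.

\begin{proposition}\label{prop:sharp}
A complex symmetric pair that is not nice has a real form with the following property. On some Zariski open subset of $\q$ there is a distribution that is killed by $\h$ and by $(\Sym\p)^K_+$, but is not locally integrable.
\end{proposition}

\begin{proof}
We may assume that the pair is semisimple. Choose $\alpha\in R$ with $k_\alpha\ge\frac32$, and a base of $R$ containing it. We use a real form constructed as in \cite{OS}. Let $\g$ be the real form on which the given involution is a Cartan involution $\theta$, and let $\fa_0\subset\g$ be a Cartan subspace for $\theta$. Let $\varepsilon$ be the automorphism of $\g$ that acts on the restricted root spaces through a character of the root lattice with values $\pm1$ and with $\varepsilon(\alpha)=-1$. Set $\sigma=\theta\varepsilon$. Over $\C$ we have $\varepsilon=\Ad(a^2)$ for some $a\in\exp\fa$, so $\sigma$ is conjugate to $\theta$. Also $\fa_0\subseteq\q$.

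Let $\delta\in\C[\p]^K$ restrict on $\fa$ to the product of the squares of the positive roots in $W\alpha$. It is real on $\q$. Put $s=\frac12-k_\alpha\le-1$. By Theorem~\ref{thm:rad}(1) and \eqref{eq:gauge}, every local branch of $\delta^s$ is killed by $(\Sym\p)^K_+$. On the complement of the locus $(\delta=d\delta=0)$, the boundary value $(\delta+i0)^s$ is a well-defined invariant distribution, and it satisfies the same equations. It fails to be integrable near any point where $\delta=0$ and $d\delta\ne0$.

To find such a point, take $b\in\fa_0$ general in $\ker\alpha$. Then $\q_b'$ has rank one, and for small $y\in\q_b'$ the function $\delta(b+y)$ is a unit times the Killing form $\kappa(y,y)$. This form is positive on $\fa_0\cap\q_b'$. It is negative on $Y+\theta Y\in\q_b'$, where $Y\in\g$ is a root vector for $\alpha$. So $\q_b'$ contains arbitrarily small isotropic vectors $y\ne0$, and $b+y$ is the required point.
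\end{proof}

Individual $F$-forms of a pair that is not nice can still behave well. For example, relative characters are smooth when $H$ is compact. Our results leave the following open.

\begin{question}
Among the $F$-forms of pairs that are not nice, which ones have only locally integrable relative characters?
\end{question}

\begin{thebibliography}{BLNS}

\bibitem[AG]{AG} A. Aizenbud and D. Gourevitch, Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem, \emph{Duke Math. J.} \textbf{149} (2009), 509--567.

\bibitem[AGS]{AGS} A. Aizenbud, D. Gourevitch and E. Sayag, $\mathfrak{z}$-finite distributions on $p$-adic groups, \emph{Adv. Math.} \textbf{285} (2015), 1376--1414.

\bibitem[At]{At} M. F. Atiyah, Resolution of singularities and division of distributions, \emph{Comm. Pure Appl. Math.} \textbf{23} (1970), 145--150.

\bibitem[BLNS]{BLNS} G. Bellamy, T. Levasseur, T. Nevins and J. T. Stafford, Quantum Hamiltonian reduction for polar representations, arXiv preprint, 2021.

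\bibitem[BE]{BE} R. Bezrukavnikov and P. Etingof, Parabolic induction and restriction functors for rational Cherednik algebras, \emph{Selecta Math.} \textbf{14} (2009), 397--425.

\bibitem[BT]{BT} F. Bruhat and J. Tits, Groupes r\'eductifs sur un corps local I, II, \emph{Publ. Math. IH\'ES} \textbf{41} (1972) and \textbf{60} (1984).

\bibitem[EG]{EG} P. Etingof and V. Ginzburg, Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism, \emph{Invent. Math.} \textbf{147} (2002), 243--348.

\bibitem[GL]{GL} E. Galina and Y. Laurent, $\mathcal{D}$-modules and characters of semisimple Lie groups, \emph{Duke Math. J.} \textbf{123} (2004), 265--309.

\bibitem[Ge]{Ge} Y. Ge, Multiplicity one and van Dijk's conjecture for connected complex symmetric spaces, arXiv:2610.14540.

\bibitem[GGH]{GGH} I. Glazer, J. Gordon and Y. I. Hendel, Integrability and singularities of Harish-Chandra characters, arXiv preprint, 2023.

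\bibitem[Gu]{Gu} J. Guo, Spherical characters on certain $p$-adic symmetric spaces, preprint, 1998.

\bibitem[Ha]{Ha} J. Hakim, Admissible distributions on $p$-adic symmetric spaces, \emph{J. Reine Angew. Math.} \textbf{455} (1994), 1--19.

\bibitem[Har]{Har} P. Harinck, Regularity of some invariant distributions on nice symmetric pairs, arXiv:1407.0934.

\bibitem[HJ]{HJ} P. Harinck and N. Jacquet, Distributions propres invariantes sur la paire sym\'etrique $(\mathfrak{gl}(4,\R),\mathfrak{gl}(2,\R)\times\mathfrak{gl}(2,\R))$, arXiv:1102.0963.

\bibitem[HC1]{HC1} Harish-Chandra, Invariant eigendistributions on a semisimple Lie group, \emph{Trans. Amer. Math. Soc.} \textbf{119} (1965), 457--508.

\bibitem[HC2]{HC2} Harish-Chandra, \emph{Admissible Invariant Distributions on Reductive $p$-adic Groups}, University Lecture Series 16, Amer. Math. Soc., 1999.

\bibitem[He]{He} G. J. Heckman, A remark on the Dunkl differential-difference operators, in \emph{Harmonic Analysis on Reductive Groups}, Progr. Math. 101, Birkh\"auser, 1991, 181--191.

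\bibitem[Hf]{Hf} D. B. Heifetz, $p$-adic oscillatory integrals and wave front sets, \emph{Pacific J. Math.} \textbf{116} (1985), 285--305.

\bibitem[Ho]{Ho} R. Howe, The Fourier transform and germs of characters (case of $Gl_n$ over a $p$-adic field), \emph{Math. Ann.} \textbf{208} (1974), 305--322.

\bibitem[KR]{KR} B. Kostant and S. Rallis, Orbits and representations associated with symmetric spaces, \emph{Amer. J. Math.} \textbf{93} (1971), 753--809.

\bibitem[LS]{LS} T. Levasseur and J. T. Stafford, Invariant differential operators on the tangent space of some symmetric spaces, \emph{Ann. Inst. Fourier} \textbf{49} (1999), 1711--1741.

\bibitem[LXY]{LXY} Y. Li, J. Xiao and J. Yu, Regularity and the Gelfand property for complex symmetric pairs, arXiv:2608.18928.

\bibitem[OS]{OS} T. Oshima and J. Sekiguchi, Eigenspaces of invariant differential operators on an affine symmetric space, \emph{Invent. Math.} \textbf{57} (1980), 1--81.

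\bibitem[RR]{RR} C. Rader and S. Rallis, Spherical characters on $p$-adic symmetric spaces, \emph{Amer. J. Math.} \textbf{118} (1996), 91--178.

\bibitem[Ri]{Ri} R. W. Richardson, Orbits, invariants, and representations associated to involutions of reductive groups, \emph{Invent. Math.} \textbf{66} (1982), 287--312.

\bibitem[Se]{Se} J. Sekiguchi, Invariant spherical hyperfunctions on the tangent space of a symmetric space, in \emph{Algebraic Groups and Related Topics}, Adv. Stud. Pure Math. 6, 1985, 83--126.

\bibitem[Xu]{Xu} H. Xue, Orbital integrals on $GL_n\times GL_n\backslash GL_{2n}$, \emph{Canad. J. Math.} \textbf{74} (2022).

\end{thebibliography}

\end{document}
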